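\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\FF}{\mathbf F}
\newcommand{\separation}{\begin{center}\rule{3cm}{1pt}\end{center}}
\newcommand{\heading}[1]{\medskip\noindent{\it #1:} }

\begin{document}

\begin{center}
{\bfseries\Large Failure of the Grushko decomposition\\[2pt] for measured equivalence relations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

By Grushko's theorem, a finitely generated group is a free product of freely indecomposable groups and a free group. By Kurosh's theorem, this decomposition is essentially unique. The uniqueness half has a counterpart for measure preserving equivalence relations: Alvarez proved a Kurosh theorem for them (\cite{Alv}), and Alvarez and Gaboriau deduced that a decomposition into freely indecomposable and treeable factors is essentially unique (\cite{AG}). We show that the existence half is false. It fails for all free actions of a certain finitely generated group (Th.~\ref{main}), and it fails for finitely presented relations (Th.~\ref{fp}), so that Dunwoody's accessibility theorem (\cite{Dun85}) does not carry over either.

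\separation

Call \emph{Grushko decomposition} of a probability measure preserving (p.m.p.) relation a countable free product decomposition in which each factor is freely indecomposable or treeable. The rank of a group is replaced here by the cost, which is additive under free products (\cite{Gab00}). A process of successive splittings therefore removes summable amounts of cost, and one might hope to pass to the limit. The following theorem excludes this, however the splittings are chosen.

\begin{theorem}[Th.~\ref{main} and \ref{fp}]
There is a finitely generated group $\Gamma$ such that the orbit relation $\cR$ of every free p.m.p.\ action of $\Gamma$ has the following properties:
\begin{enumerate}
\item $\cR$ is finitely presented (Def.~\ref{deffp});
\item $\cR$ is not treeable;
\item every freely indecomposable free factor of $\cR$ has finite classes.
\end{enumerate}
In particular, $\cR$ has no Grushko decomposition.
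\end{theorem}

Kurosh found an infinitely generated group with no decomposition into indecomposable factors (\cite{Kur}). Our group is built on the pattern of the finitely generated inaccessible group of Dunwoody (\cite{Dun93}). Inaccessibility of the group does not, however, explain the theorem. An orbit relation has many more splittings than the acting group, and neither kind of accessibility implies the other.

\begin{theorem}[Cor.~\ref{dunwoody} and \ref{oneended}]
Every free p.m.p.\ action of Dunwoody's inaccessible group is treeable, and this group is measure equivalent to the free group $\FF_2$. On the other hand, there is a finitely generated one-ended group none of whose free p.m.p.\ actions has a Grushko decomposition.
\end{theorem}

Our obstruction sets two properties against each other. The group $\Gamma$ contains a subgroup $K$, an involution $\sigma$ and finite subgroups $V_m$. A subrelation which contains the $K$-orbits and most pairs $(x,\sigma x)$ must contain most pairs $(x,gx)$ with $g\in V_m$, uniformly in $m$ (Prop.~\ref{rigid}). A Grushko decomposition would let us separate these last pairs by deleting from a tree a set of very small measure (Prop.~\ref{key}).

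The closest work after \cite{Alv} and \cite{AG} adapts structure trees and accessibility to Borel graphs (\cite{CPTT}, \cite{Jar}, \cite{Pic}). In particular, Ishikura gives a cohomological criterion for decomposing a Borel graph up to quasi-isometry (\cite{Ish}). These results concern the finite cuts of a given graph. We have to exclude all free product decompositions of the relation, including those which, as for surface groups (\cite{CGMT}), do not come from finite cuts.

\separation

Throughout, $(X,\mu)$ is an atomless standard probability space with a fixed Borel linear order. Relations are Borel, have countable classes and preserve $\mu$. Null sets are neglected. A relation defined on a Borel subset of $X$ is extended to $X$ by equality. If a group $L$ acts on $X$, its orbit relation is denoted by $\cR_L$.

\section{Free products and invariant vertices}

This part collects what we need from \cite{Alv} and \cite{AG}, in the form of an existence and uniqueness statement for fixed vertices.

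\subsection{The arboretum of a free product}

Let $\cR=\star_{i\in I}\cR_i$ be a countable free product. To each $\cR$-class $C$ we attach a bipartite graph. Its vertices are the points of $C$ and the $\cR_i$-classes contained in $C$, classes of different factors being regarded as different vertices. Each point is joined to the classes that contain it. This graph is connected because the $\cR_i$ generate $\cR$, and has no circuit because they are freely independent. Following \cite{Alv}, we call this field of trees the \emph{arboretum} of the decomposition.

\begin{definition}[Invariant vertex]
Let $\cS$ be a subrelation of $\cR$ and $Z$ an $\cS$-invariant Borel set. An $\cS$-invariant vertex on $Z$ is a Borel choice, for $x\in Z$, of a vertex $v(x)$ in the tree of the $\cR$-class of $x$, such that $v$ is constant on $\cS$-classes.
\end{definition}

Here ``Borel'' means that the type of $v(x)$ and a point representing it are given by Borel functions of $x$.

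\begin{lemma}\label{unique}
Let $\cS$ be a subrelation of $\cR$, and $Z$ a non-null $\cS$-invariant set on which the $\cS$-classes are infinite.
\begin{enumerate}
\item There is no Borel map, constant on $\cS$-classes, which assigns to each $x\in Z$ a non-empty finite subset of its $\cR$-class.
\item In the arboretum of a decomposition of $\cR$ there is at most one $\cS$-invariant vertex on $Z$, and its values are infinite classes of the factors.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a map as in point 1, let $f(x)$ be the least point of the set assigned to $x$. The fibres of $f$ are countable, so they have a Borel transversal by the Lusin--Novikov theorem. They are thus the classes of a p.m.p.\ relation with a fundamental domain, and so are finite. But each of them contains an $\cS$-class.

By point 1, an invariant vertex is almost nowhere a point or a finite class. If two invariant vertices differed on a non-null set, the first point of $X$ on the geodesic from one to the other would contradict point 1 on that set.
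\end{proof}

\subsection{Freely indecomposable relations}

\begin{definition}[Alvarez--Gaboriau, \cite{AG}]
A relation $\cS$ is freely indecomposable if, for every decomposition $\cS=\star_j\cS_j$, there are Borel sets $U_j$ whose $\cS$-saturations partition $X$ and such that $\cS|_{U_j}=\cS_j|_{U_j}$.
\end{definition}

We shall use the following known results.

\begin{itemize}
\item[(a)] (Kurosh theorem, \cite{Alv}.) A subrelation $\cS$ of $\cR=\star_i\cR_i$ has a decomposition $\cS=(\star_k\cS_k)\star\cT$, where $\cT$ is treeable and $\cS_k\subset\phi_k^{-1}\cR_{i(k)}\phi_k$ for some partial isomorphism $\phi_k\in[[\cR]]$.
\item[(b)] (\cite{Gab00}, \cite{Alv}.) Hyperfinite relations are treeable. Treeability passes to subrelations, to free products, and from a Borel set to its saturation.
\item[(c)] (\cite{AG}.) A freely indecomposable relation has finite classes on every invariant set on which it is treeable.
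\item[(d)] (\cite{AG}.) If $K$ is a non-amenable group whose first $\ell^2$-Betti number vanishes, then $\cR_K$ is freely indecomposable for every free p.m.p.\ action of $K$. This applies to non-amenable products of two infinite groups.
\end{itemize}

\begin{lemma}[see also \cite{AG}]\label{exist}
Let $\cS$ be a freely indecomposable subrelation of $\cR=\star_i\cR_i$, and $Y$ the union of its infinite classes. Then there is an $\cS$-invariant vertex on $Y$.
\end{lemma}

\begin{proof}
Apply the definition to the decomposition (a). This gives sets $U_k$ for the factors $\cS_k$ and a set $U$ for $\cT$. By (b) and (c), the saturation of $U$ does not meet $Y$. Hence the class of $x\in Y$ meets exactly one $U_k$. The intersection is infinite by Lemma~\ref{unique}, and it lies in a single $\cS_k$-class. Its image under $\phi_k$ therefore lies in a single $\cR_{i(k)}$-class, which we take as $v(x)$.
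\end{proof}

\section{Towers of finite groups}

We now describe Dunwoody's construction in general form, together with the splittings that it induces on orbit relations. We then treat the case in which these splittings can be made to converge.

\subsection{The group of a tower and its splittings}

\begin{definition}[Tower]
A tower consists of finite groups $H_m\le E_m\le V_m$ $(m\ge0)$ and of embeddings $E_m\le V_{m+1}$ such that, inside $V_{m+1}$,
\[
H_m\le H_{m+1},\qquad E_m\cap E_{m+1}=H_m,\qquad V_{m+1}=\langle E_m,H_{m+1}\rangle .
\]
\end{definition}

Given a tower, set $P=V_0\star_{E_0}V_1\star_{E_1}V_2\star_{E_2}\cdots$ and $H=\bigcup_mH_m\le P$. Choose a finitely generated group $K$ containing $H$, and put
\[
\Gamma=P\star_HK .
\]
Let $P_m=\langle V_j:j\le m\rangle$ and $P'_m=\langle V_j:j>m\rangle$. Since $H\le P'_m$, we may form $Q_m=P'_m\star_HK$. Then $Q_{-1}=\Gamma$ and, for $m\ge0$,
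\begin{equation}\label{split}
\Gamma=P_m\star_{E_m}Q_m,\qquad Q_{m-1}=V_m\star_{E_m}Q_m .
\end{equation}

\heading{Example (Dunwoody, \cite{Dun93})}
Let $I_m=\{-m-1,\dots,m+1\}$, let $H_m$ be the symmetric group of $I_m$, and let $V_m=(\mathbb Z/2)^{I_m}\rtimes H_m$. Let $E_m$ be generated by $H_m$ and the indicator function of $I_m$. Take for $K$ the group of permutations of $\mathbb Z$ generated by the transposition $(0\;1)$ and the shift. The resulting group is Dunwoody's inaccessible group $J$. Here $K$ is amenable and $[E_m:H_m]=2$.

\begin{lemma}\label{group}
The group $\Gamma$ is generated by $V_0$ and $K$. Moreover $V_m\cap K=H_m$ and $\bigcap_nQ_n=K$.
\end{lemma}

\begin{proof}
The first assertion follows by induction from $V_{m+1}=\langle E_m,H_{m+1}\rangle$. By \eqref{split} we have $P_n\cap Q_n=E_n$. So an element of $P_m$ which belongs to every $Q_n$ lies in $E_m\cap E_{m+1}=H_m$. This proves the second assertion, and also that $\bigcap_nP'_n=H$.

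Let $g\notin K$. A reduced word for $g$ in $P\star_HK$ has a letter $p\in P\smallsetminus H$, and the $H$-double cosets of the letters depend only on $g$. A reduced word of $P'_n\star_HK$ is still reduced in $\Gamma$. Hence $g\in Q_n$ forces $p\in P'_n$, which cannot hold for all $n$.
\end{proof}

Fix a free p.m.p.\ action of $\Gamma$ on $X$. Let $D_m$ be any Borel fundamental domain for $E_m$, and let $\cT_m$ be the restriction of $\cR_{V_m}$ to $D_m$. This relation has finite classes.

\begin{lemma}\label{factor}
For every $m$, we have $\cR_\Gamma=\cT_0\star\dots\star\cT_m\star\cR_{Q_m}$.
\end{lemma}

\begin{proof}
It suffices to show that $\cR_{Q_{m-1}}=\cT_m\star\cR_{Q_m}$. The two factors generate, since $\cR_{V_m}$ is generated by $\cT_m$ and $\cR_{E_m}$. Consider a cycle whose steps are non-trivial and belong alternately to the two factors. All its points lie in $D_m$, so no step is given by an element of $E_m$. The cycle thus spells a reduced word of $V_m\star_{E_m}Q_m$ which fixes a point, contradicting the freeness of the action.
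\end{proof}

The next statement says that all the indecomposability of $\cR_\Gamma$ is carried by $K$.

\begin{proposition}\label{locate}
Let $\cS$ be a freely indecomposable subrelation of $\cR_\Gamma$, and $Y$ the union of its infinite classes. There is a Borel choice, for $x\in Y$, of a $K$-orbit $\kappa(x)\subset\Gamma x$ which depends only on the $\cS$-class of $x$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{unique}, \ref{exist} and \ref{factor}, there is a unique $\cS$-invariant choice of a $Q_m$-orbit $w_m(x)\subset\Gamma x$ on $Y$. Uniqueness gives $w_{m+1}(x)\subset w_m(x)$. By Lemma~\ref{group}, the set $\kappa(x)=\bigcap_mw_m(x)$ is either empty or a $K$-orbit. We must show that the invariant set $Y_0$ on which it is empty is null.

The Bass--Serre tree of $P_m\star_{E_m}Q_m$ is realized on each $\Gamma$-orbit, with the $P_m$-orbits and $Q_m$-orbits as vertices and the $E_m$-orbits as edges. Let $p_m(x)$ be the last edge of the geodesic from $P_mx$ to $w_m(x)$.

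Let $x,y\in Y_0$ be $\cS$-equivalent, and choose points $x=x_0,\dots,x_r=y$ with $x_{j+1}\in V_0x_j\cup Kx_j$. The edges $E_mx_j$ span a connected subgraph containing $P_mx$ and $P_my$. For large $m$ no $x_j$ belongs to $w_m(x)$, so this subgraph avoids the vertex $w_m(x)$. Hence $p_m(x)=p_m(y)$ for large $m$.

It follows that $\cS|_{Y_0}$ is the increasing union over $n$ of the relations
\[
\{(x,y)\in\cS|_{Y_0}\;:\;p_m(x)=p_m(y)\text{ for all }m\ge n\}.
\]
These have finite classes by point 1 of Lemma~\ref{unique}. So $\cS|_{Y_0}$ is hyperfinite, and $Y_0$ is null by (b) and (c).
\end{proof}

\subsection{Towers of index two}

By Lemma~\ref{factor}, the relation $\cR_K$ and the $\cT_m$ $(m\ge0)$ are freely independent. Whether they generate $\cR_\Gamma$ depends on the domains $D_m$. We shall choose these at random.

\begin{theorem}\label{two}
Suppose that $[E_m:H_m]=2$ for all $m$. Then, for every free p.m.p.\ action of $\Gamma$, there is a treeable relation $\cT$ such that $\cR_\Gamma=\cR_K\star\cT$.
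\end{theorem}

\begin{proof}
Let $\cE_m$ be the standard Borel space of $E_m$-orbits. The elements of the $\cE_m$ are the edges of the Bass--Serre tree of $P$, realized on each $P$-orbit; this tree is locally finite. Each $e\in\cE_m$ is the union of two $H_m$-orbits, its \emph{halves}. Give the label $0$ to the half containing the least point of $e$, and the label $1$ to the other.

A half $A$ of $e$ determines a \emph{successor} $E_{m+1}A\in\cE_{m+1}$ of $e$, together with a half $H_{m+1}A$ of this successor, which we call the \emph{entrance}. The two successors of $e$ are distinct, because $E_m\cap E_{m+1}=H_m$. A chain of successors is a geodesic of the Bass--Serre tree. So the iterated successors of $e$ are pairwise distinct and form a binary tree.

Suppose that one half of each orbit has been \emph{selected} in a Borel way. Let $D_m$ consist of the least points of the selected halves of level $m$, and let $\cS=\cR_K\star(\star_m\cT_m)$. Say that the step from $e$ to a successor is \emph{open} if the entrance is not the selected half. Say that $e$ is \emph{bad} if it is not contained in a single $\cS$-class.

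We claim that a bad orbit $e\in\cE_m$ has an open step to a bad successor. Let $A$ be a half of $e$ and $e'$ the corresponding successor. If the step to $e'$ is not open, or if $e'$ is not bad, then $A$ is contained in the $\cS$-class of the point $e'\cap D_{m+1}$. Suppose this happens for both halves. The two points obtained lie in the same $V_{m+1}$-orbit, so they are $\cT_{m+1}$-equivalent, and $e$ is not bad. This proves the claim. Every bad orbit therefore starts an infinite open path.

We now make the selection. Join two distinct elements of $\cE_m$ if they are at distance at most $2m$ in a Bass--Serre tree. This Borel graph is locally finite, so it has a proper Borel colouring $c_m:\cE_m\to\mathbb N$ (\cite{KST}). Let $\omega(m,n)$, for $m,n\in\mathbb N$, be independent fair bits, and select in $e\in\cE_m$ the half labelled $\omega(m,c_m(e))$.

The iterated successors of a fixed orbit use pairwise distinct bits. Hence the steps of its binary tree are open independently with probability $1/2$. The open cluster of the root is a non-degenerate critical Galton--Watson tree, and is almost surely finite. By Fubini's theorem there is an $\omega$ such that $E_0x$ is not bad for almost every $x$. Then $\cS$ contains $\cR_{E_0}$, $\cT_0$ and $\cR_K$, so $\cS=\cR_\Gamma$ by Lemma~\ref{group}. Finally $\cT=\star_m\cT_m$ is treeable by (b).
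\end{proof}

\begin{corollary}\label{dunwoody}
Every free p.m.p.\ action of Dunwoody's group $J$ is treeable, and $J$ is measure equivalent to $\FF_2$.
\end{corollary}

\begin{proof}
As $K$ is amenable, $\cR_K$ is hyperfinite by the Ornstein--Weiss theorem, so $\cR_J$ is treeable. The group $J$ is finitely generated and has infinitely many ends. A finitely generated non-amenable group with a treeable free p.m.p.\ action is measure equivalent to $\FF_2$ (\cite{Hjo}, \cite{Gab05}).
\end{proof}

\heading{Remark}
Accessibility of finitely generated groups is therefore not an invariant of measure equivalence.

\section{Relations without a Grushko decomposition}

When the indices $[E_m:H_m]$ grow quickly, the branching process above survives. We construct a tower for which no other way of splitting the relation can succeed.

\subsection{The Heisenberg tower}

Let $k_0\subset k_1\subset\cdots$ be finite fields, with $k_m$ of order $q_m=2^{2^m}$. Using their additive groups, put
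\[
H_m=k_1\times\dots\times k_m,\qquad E_m=H_m\times k_m .
\]
Thus $H_0$ is trivial and $E_0$ has order two. We set $V_0=E_0=\{1,\sigma\}$. Let $U_m$ be the set $k_{m+1}\times k_m\times k_{m+1}$ with the group law
\[
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab'),
\]
and let $V_{m+1}=H_m\times U_m$. We embed
\begin{align*}
E_m&=H_m\times\{(0,b,0)\},\\
H_{m+1}&=H_m\times\{(a,0,0)\},\\
E_{m+1}&=H_m\times\{(a,0,c)\}
\end{align*}
in $V_{m+1}$, the last factor of $E_{m+1}=H_{m+1}\times k_{m+1}$ being the coordinate $c$. Since
\begin{equation}\label{conj}
(a,0,0)\,(0,b,0)\,(a,0,0)^{-1}=(0,b,ab),
\end{equation}
the groups $E_m$ and $H_{m+1}$ generate $V_{m+1}$, and we have defined a tower. We record two numerical facts, the second being valid for $m\ge3$:
\begin{equation}\label{numbers}
\theta:=\prod_{m\ge0}\Bigl(1-\frac1{q_m}\Bigr)>0,\qquad
\frac{[V_m:H_m]}{|H_m|}=\frac{q_{m-1}q_m}{q_1\cdots q_m}=\frac1{q_1\cdots q_{m-2}} .
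\end{equation}

It remains to choose $K$. The lamplighter group $(\mathbb Z/2)\wr\mathbb Z$ embeds in a finitely presented group $L$ (Baumslag's construction; see \cite{GLSZ}). Choose a basis $h_0,h_1,\dots$ of the $\mathbb Z/2$-vector space $H$ such that each $H_m$ is spanned by an initial segment, and identify $h_j$ with the lamp at position $j$. We take
\[
K=L\times\FF_2 .
\]
This group is finitely presented and satisfies the hypothesis of (d). From now on $\Gamma=P\star_HK$ denotes the group built from these data. It is finitely generated by Lemma~\ref{group}.

The next lemma is a form of the classical estimate for the angle between the spaces of vectors fixed by two generating subgroups of a Heisenberg group (compare \cite{EJ}).

\begin{lemma}\label{angle}
Let $\xi$ be an $H$-fixed vector in a unitary representation of $\Gamma$. For a finite subgroup $F$, let $d(F)$ be the square of the distance from $\xi$ to the space of $F$-fixed vectors. Then $d(V_m)\le\theta^{-1}d(V_0)$ for all $m$.
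\end{lemma}

\begin{proof}
The subgroup $A=\{(0,b,c)\}$ of $V_{m+1}$ is abelian and normal, and $V_{m+1}=AH_{m+1}$. Decompose $\xi=\sum_\chi\xi_\chi$ according to the characters of $A$. As $A$ is normal, the component $\xi_1$ is fixed by $H_{m+1}$, hence by $V_{m+1}$. Therefore
\[
d(V_{m+1})=\sum_{\chi\ne1}\|\xi_\chi\|^2 .
\]
For $a\in k_{m+1}$ let $A_a=\{(0,b,ab):b\in k_m\}$. By \eqref{conj}, these subgroups are conjugate under $H_{m+1}$, so that
\begin{equation}\label{conjugates}
d(A_0)=d(A_a)=\sum_{\chi|_{A_a}\neq1}\|\xi_\chi\|^2 .
\end{equation}
Write a non-trivial character as $\chi(0,b,c)=\alpha(b)\beta(c)$. If $\beta$ is trivial, then $\chi$ is non-trivial on every $A_a$. Otherwise, consider the homomorphism from $k_{m+1}$ to the dual group of $k_m$ which sends $a$ to the character $b\mapsto\beta(ab)$. No $b\ne0$ is annihilated by all these characters, so this homomorphism is onto. Hence $\chi$ is trivial on $A_a$ for a proportion exactly $1/q_m$ of the elements $a$.

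Averaging \eqref{conjugates} over $a$, and using $A_0\le E_m\le V_m$, we obtain
\[
\Bigl(1-\frac1{q_m}\Bigr)\,d(V_{m+1})\le d(A_0)\le d(V_m).
\]
The lemma follows by induction.
\end{proof}

We apply this to the positive definite function attached to an equivalence relation (see \cite{IKT}).

\begin{proposition}\label{rigid}
Consider a p.m.p.\ action of $\Gamma$ on $X$, and let $\cS$ be a relation on $X$ containing $\cR_H$. Put $\delta(g)=\mu\{x:(x,gx)\notin\cS\}$. Then, for every $m$,
\[
\frac1{|V_m|}\sum_{g\in V_m}\delta(g)\le\frac{\delta(\sigma)}{2\theta}.
\]
\end{proposition}

\begin{proof}
The function $\varphi=1-\delta$ satisfies $\varphi(g'g^{-1})=\int\mathbf 1_{\cS}(gx,g'x)\,d\mu(x)$. The indicator function of an equivalence relation is a positive definite kernel, so $\varphi$ is positive definite. Write $\varphi(g)=\langle\pi(g)\xi,\xi\rangle$, where $\pi$ is a unitary representation and $\xi$ a unit vector. Since $\varphi=1$ on $H$, the vector $\xi$ is $H$-fixed. For a finite subgroup $F$, the projection onto the $F$-fixed vectors is the average of $\pi$ over $F$. So $d(F)$ is the average of $\delta$ over $F$, and Lemma~\ref{angle} gives the result.
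\end{proof}

\subsection{Freely indecomposable free factors}

Fix a free p.m.p.\ action of $\Gamma$ on $X$. The relation $\cR_K$ is freely indecomposable and has infinite classes. By Lemmas~\ref{unique} and \ref{exist}, it has a unique invariant vertex in the arboretum of any free product containing it. The following proposition is the heart of the argument.

\begin{proposition}\label{key}
Let $\cR$ be a relation on $X$ of which $\cR_\Gamma$ is a free factor, for instance $\cR=\cR_\Gamma$. Let $\cR=\star_i\cR_i$ be any decomposition, and let $v$ be the $\cR_K$-invariant vertex of its arboretum. If $\cR_i$ is freely indecomposable, then
\[
Z=\{x\in X: v(x)\text{ is a class of the factor }\cR_i\}
\]
is a null set.
\end{proposition}

\begin{proof}
The set $Z$ is $K$-invariant. Suppose that $\mu(Z)>0$.

\smallskip
\emph{Distinct $K$-orbits have distinct vertices.} Fix $m$. By Lemma~\ref{factor}, there is a decomposition of $\cR$ with $\cR_{Q_m}$ as a factor. In the arboretum of this second decomposition, Lemma~\ref{exist} assigns a vertex $w(C)$ to each infinite $\cR_i$-class $C$. For $x\in Z$ the class $v(x)$ is infinite, so $x\mapsto w(v(x))$ is an $\cR_K$-invariant vertex on $Z$. So is $x\mapsto Q_mx$. By uniqueness,
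\[
w(v(x))=Q_mx\qquad(x\in Z).
\]
If $x\in Z$ and $v(gx)=v(x)$, then $gx\in Z$, and hence $Q_mgx=Q_mx$. As the action is free and $m$ is arbitrary, Lemma~\ref{group} gives $g\in K$.

For $x\in Z$ and $g\in\Gamma\smallsetminus K$, we may therefore define $p(x,g)$ as the first point of $X$ on the geodesic from $v(x)$ to $v(gx)$. It depends only on the two orbits $Kx$ and $Kgx$.

\smallskip
\emph{A small separating set.} Put
\[
B_m=\{p(x,g)\;:\;x\in Z,\ g\in V_m\smallsetminus H_m\}.
\]
This makes sense because $V_m\cap K=H_m$. We obtain the same set if $x$ ranges only over a fundamental domain for $H_m$ in $Z$, and $g$ only over representatives of the non-trivial cosets $H_mg$ in $V_m$. Such a fundamental domain has measure at most $1/|H_m|$. Each map $x\mapsto p(x,g)$ has its graph in $\cR$, so it sends a Borel set to a Borel set of no larger measure. Hence
\[
\mu(B_m)\le\frac{[V_m:H_m]}{|H_m|},
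\]
and $\sum_m\mu(B_m)<\infty$ by \eqref{numbers}.

\smallskip
\emph{The contradiction.} Let $\cS_m$ be the set of pairs $(x,y)\in\cR$ such that the geodesic from $v(x)$ to $v(y)$ contains no point of $B_m$. This says that $v(x)$ and $v(y)$ lie in the same component of the tree with the points of $B_m$ deleted. So $\cS_m$ is an equivalence relation, and it contains $\cR_K$. Let $\delta_m$ be the function attached to it in Proposition~\ref{rigid}.

By construction, $\delta_m(g)\ge\mu(Z)$ for every $g\in V_m\smallsetminus H_m$. These elements form at least half of $V_m$. Proposition~\ref{rigid} thus gives
\[
\delta_m(\sigma)\ge\theta\,\mu(Z)\qquad\text{for all }m.
\]
On the other hand, the set $\limsup_mB_m$ is null by the Borel--Cantelli lemma, and so is its $\cR$-saturation. For $x$ outside this saturation, the geodesic from $v(x)$ to $v(\sigma x)$, being finite, meets only finitely many $B_m$. Hence $\delta_m(\sigma)\to0$, a contradiction.
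\end{proof}

\begin{theorem}\label{main}
For every free p.m.p.\ action of $\Gamma$, the relation $\cR_\Gamma$ is not treeable, and each of its freely indecomposable free factors has finite classes. In particular, $\cR_\Gamma$ has no Grushko decomposition.
\end{theorem}

\begin{proof}
By (c) and (d), the subrelation $\cR_K$ is not treeable. So neither is $\cR_\Gamma$.

Let $\cR_\Gamma=\cS\star\cS'$ with $\cS$ freely indecomposable. Let $Y$ be the union of the infinite $\cS$-classes, and $v$ the $\cR_K$-invariant vertex. With $\kappa$ as in Proposition~\ref{locate}, the map $x\mapsto v(\kappa(x))$ is an $\cS$-invariant vertex on $Y$. By uniqueness, $v(\kappa(x))$ is the $\cS$-class of $x$. So $\kappa(x)$ is contained in the null set $Z$ given by Proposition~\ref{key} for the factor $\cS$. Thus $Y$ is contained in the $\cR_\Gamma$-saturation of $Z$, and is null.

In a Grushko decomposition all factors would therefore be treeable, and $\cR_\Gamma$ would be treeable by (b).
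\end{proof}

\heading{Remark}
If we take all the fields $k_m$ of order two, we obtain a tower of index two with the same groups $H$ and $K$. By Theorem~\ref{two}, every free p.m.p.\ action of the resulting group has the Grushko decomposition $\cR_K\star\cT$. For both groups, $\cR_K$ is the decreasing intersection of the free factors $\cR_{Q_m}$. For one group it is always a free factor, and for the other it never is.

\subsection{Finite presentation and one-ended groups}

For a finitely presented group, Dunwoody bounds the number of splittings over finite subgroups in terms of the number of simplices of a presentation complex (\cite{Dun85}). The corresponding finiteness condition for relations is expressed with the fields of complexes of \cite{Gab02}.

\begin{definition}[Finitely presented relation]\label{deffp}
A p.m.p.\ relation $\cR$ is finitely presented if one can assign, in a Borel way, a connected and simply connected simplicial $2$-complex to each class $C$, and a base point in $C$ to each of its simplices, so that the number of simplices based at $x$ is an integrable function of $x$.
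\end{definition}

Thus $\cR$ acts quasi-freely and with finite covolume on a field of simply connected complexes. No uniform bound on the degrees is required. By subdividing, one may also use polygonal $2$-cells, provided that each is counted with its number of sides.

\begin{theorem}\label{fp}
For every free p.m.p.\ action of $\Gamma$, the relation $\cR_\Gamma$ is finitely presented. Hence there are ergodic finitely presented relations with no Grushko decomposition.
\end{theorem}

\begin{proof}
Fix a finite presentation of $K$ whose generators include the two standard generators of the lamplighter group. As $H_m$ has dimension $n_m=2^{m+1}-2$, its elements have word length at most $3n_m$. Inside a $\Gamma$-orbit we use three kinds of simply connected spaces:
\begin{itemize}
\item on each $K$-orbit, the Cayley $2$-complex of the presentation;
\item on each $P$-orbit, the Bass--Serre tree, whose vertices are the $V_m$-orbits and whose edges are the $E_m$-orbits $(m\ge0)$;
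\item on each $H$-orbit, the tree $\Theta$ whose vertices are the $H_m$-orbits $(m\ge0)$, an $H_m$-orbit $A$ being joined to $H_{m+1}A$.
\end{itemize}
The tree $\Theta$ maps to the Bass--Serre tree: the $H_m$-orbit $A$ goes to $V_mA$, and the edge from $A$ to $H_{m+1}A$ goes to $E_mA$. It also maps to the Cayley complex: $A$ goes to its least point, and the same edge goes to the lexicographically first shortest path between the images of its ends. This path has length at most $3n_{m+1}$.

Attach $\Theta\times[0,1]$ along these two maps, for every $H$-orbit. The result is a graph of connected and simply connected spaces whose underlying graph is the Bass--Serre tree of $P\star_HK$. It is therefore connected and simply connected.

The Cayley complexes contribute a bounded number of cells per point. Base every other cell at the least point of the finite orbit which indexes it. At level $m$, the new vertices and edges have total measure at most $3/|H_m|$. The new $2$-cells have measure $1/|H_m|$ and at most $3n_{m+1}+3$ sides. Since $|H_m|\ge2^{2^m}$ for $m\ge1$, we have
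\[
\sum_m\frac{3n_{m+1}+6}{|H_m|}<\infty .
\]
So $\cR_\Gamma$ is finitely presented. For the last assertion, apply Theorem~\ref{main} to a Bernoulli action.
\end{proof}

The ends of $\Gamma$ can also be removed without affecting the conclusion.

\begin{corollary}\label{oneended}
There is a finitely generated one-ended group $\Lambda$ none of whose free p.m.p.\ actions has a Grushko decomposition.
\end{corollary}

\begin{proof}
Let $s_1,\dots,s_r$ generate $\Gamma$. For each element $\gamma$ of infinite order among the $s_i$ and the $s_is_j$, amalgamate to $\Gamma$ two copies of $\FF_2=\langle a,b\rangle$, identifying $[a,b]$ with $\gamma$ in each. Let $\Lambda$ be the resulting group. The two copies attached to $\gamma$ generate the fundamental group $\Sigma_\gamma$ of a closed surface of genus two.

Let $\Lambda$ act without inversions on a tree with finite edge stabilizers. Each $\Sigma_\gamma$ is one-ended, so it fixes a vertex. Hence all the $s_i$ and $s_is_j$ are elliptic, and $\Gamma$ fixes a vertex by Serre's lemma (\cite{Ser}, I.6.5). This is the vertex fixed by $\Sigma_\gamma$, since $\Gamma\cap\Sigma_\gamma$ is infinite. So $\Lambda$ fixes a vertex, and it is one-ended by Stallings' theorem.

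For every free p.m.p.\ action of $\FF_2$, the orbit relation of $\langle[a,b]\rangle$ is a free factor of $\cR_{\FF_2}$ (\cite{CGMT}, extending \cite{Gab05}). Consider a free p.m.p.\ action of $\Lambda$, and choose a complementary factor in each attached copy of $\FF_2$. By the normal form in an amalgam, $\cR_\Lambda$ is the free product of $\cR_\Gamma$ and these complements. So Proposition~\ref{key} applies to $\cR_\Lambda$.

In a Grushko decomposition of $\cR_\Lambda$, the $\cR_K$-invariant vertex $v(x)$ would therefore be a class of some treeable factor $\cR_i$ on a non-null set. Choose a point $f(x)\in v(x)$ in a Borel way, and restrict to a non-null set on which $f$ is injective. Then $f$ embeds the corresponding restriction of $\cR_K$ in $\cR_i$. By (b), the relation $\cR_K$ is treeable on a non-null invariant set, contradicting (c) and (d).
\end{proof}

\heading{Remark}
The group $\Gamma$ is inaccessible by \eqref{split}, so it is not finitely presented, although its orbit relations are. We do not know whether a free p.m.p.\ action of a finitely presented \emph{group} can fail to have a Grushko decomposition.

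\end{document}
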